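\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\providecommand{\C}{}\renewcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tsph}{\operatorname{T}_{\mathrm{sph}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thr}{Theorem}[section]
\newtheorem*{thr*}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{prop}[thr]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\newtheorem{example}[thr]{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\begin{document}
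\title{Residue construction of quantized Coulomb branches for arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize a quantized BFN Coulomb branch inside its abelianization by poles and residues, with no assumption on the flavors. The residue relation involves an excess Euler class. The result holds in homology and in $K$-theory for every parahoric subgroup, and it has a version for $\hbar=0$ and for roots of unity. We find the exact set of flavors at which Klyuev's generic description fails. As an application, we prove that the sphere trace of a conical Coulomb branch is positive, and hence that every such Coulomb branch has an even unitary short star-product.
\end{abstract}

\section{Introduction}

Fix a connected complex reductive group $G$ and a finite-dimensional representation $N$. The quantized Coulomb branch $\mc A_{G,N}$ of Braverman, Finkelberg and Nakajima~\cite{BFN} is a convolution algebra that depends on $\hbar$ and on flavor parameters. Let $T$ be a maximal torus, with cocharacter lattice $Y$, roots $\Delta$ and Weyl group $W$. Write $\xi_1,\dots,\xi_n$ for the weights of $N$, and $b_i$ for the flavor of the irreducible summand to which $\xi_i$ belongs. For the moment take $\hbar=1$.

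Equivariant localization embeds $\mc A_{G,N}$ into $\mc A_{T,N,loc}=\bigoplus_{\lambda\in Y}\C[\mf t]_{loc}\,r_\lambda$, where all $\alpha+k$ with $\alpha\in\Delta$, $k\in\Z$ are inverted \cite[Remark~5.23]{BFN}. The target is an algebra of difference operators: if $t^\lambda f(x)=f(x+\lambda)t^\lambda$, then by \cite[(4.10)]{BFN}
\begin{equation}\label{EqE}
r_\lambda=e_\lambda t^\lambda,\qquad e_\lambda=\prod_{i=1}^n\ \prod_{\xi_i(\lambda)\le m<0}(\xi_i+b_i+m+\tfrac12).
\end{equation}

Descriptions of such images by residues go back to Ginzburg, Kapranov and Vasserot~\cite{GKV}; see \cite{KV,SS} for particular Coulomb branches. Klyuev~\cite{K} found one for all $G,N$, provided that no linear factor of any $e_\lambda$ is proportional to an $\alpha+k$. This holds for generic flavors. Cri\c{s}an~\cite{Cr} treated Iwahori and spherical algebras, in homology and $K$-theory, under a coprimality assumption called gluability. His result quantizes the gluing construction of \cite{Te,GW}. For commutative Coulomb branches, Webster~\cite{We} gave a description by blowups and removed gluability from the functoriality results of~\cite{GW}.

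Here we remove the genericity and gluability assumptions from the residue description. For $\alpha\in\Delta$, an integer $k\ge0$ and $\lambda\in Y$ with $\alpha(\lambda)\ge k$, put
\begin{equation}\label{EqC}
\mu=s_\alpha(\lambda)+k\check\alpha,\qquad
c_{\alpha,k,\lambda}=\prod_{i=1}^n\ \prod_{\substack{\xi_i(\mu)\le m<\xi_i(\lambda)\\ 0\le m<k\xi_i(\check\alpha)}}(\xi_i+b_i+m+\tfrac12).
\end{equation}
Let $\Res_{\alpha,k}f$ be the restriction of $(\alpha+k)f$ to the hyperplane $\alpha+k=0$. In the setting of~\cite{K} the main theorem reads as follows.

\begin{thr*}[Theorem~\ref{ThrMain} and Proposition~\ref{PropExcess}]
For all $G,N$ and all flavors, the image of $\mc A_{G,N}$ consists of the $W$-invariant elements $\sum f_\lambda r_\lambda\in\mc A_{T,N,loc}$ such that
\begin{enumerate}
\item all poles of the $f_\lambda$ are simple;
\item $\Res_{\alpha,k}f_\mu+c_{\alpha,k,\lambda}\Res_{\alpha,k}f_\lambda=0$ for all $\alpha,k,\lambda,\mu$ as in~\eqref{EqC}.
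\end{enumerate}
\end{thr*}

The relation in~\cite{K} is ours multiplied by $e_\mu$, so it becomes empty when $e_\mu$ vanishes on the hyperplane. Corollary~\ref{CorCompare} lists the flavors for which the description in~\cite{K} gives too large a set. For the adjoint representation of a simple group they are the $b\in\frac12+\Z$ other than $\frac12$.

Theorem~\ref{ThrMain} is proved in homology and in $K$-theory, for any parahoric subgroup and any lattice in $N((z))$ stable under it. For numerical parameters it needs only that $\hbar\ne0$, or that $q$ is not a root of unity. In the remaining cases the poles collide. Theorem~\ref{ThrCollide} covers these too: it has no hypothesis on the parameters, but the coefficients of its relations are given by a recursion instead of a product. The method, reduction to invariant curves, is that of \cite{GKM,Br} and \cite[Section~5]{BFN}. The new step is to keep track of the jump of the BFN space along such a curve.

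We apply the main theorem to the sphere trace $\Tsph$ of a conical Coulomb branch. This trace comes from physics \cite{DFPY,GO} and was constructed mathematically in~\cite{K}; see also~\cite{Zh}. Gaiotto~\cite{Ga} conjectured that it is positive, outlined an argument, and checked it in examples. Positive traces were studied for tori in \cite{EKRS,KAb} and for some rank one theories in~\cite{KV}.

\begin{thr*}[Theorem~\ref{ThrPositive} and Corollary~\ref{CorStar}]
Let the Coulomb branch $\mc M_{G,N}$ be conical and let the $b_i$ be purely imaginary. There is an explicit antilinear automorphism $\rho$ of $\mc A_{G,N}$, whose square is the parity automorphism, such that $\Tsph(a\rho(a))>0$ for all $a\neq0$. For $b_i=0$ this gives an even unitary short star-product on $\C[\mc M_{G,N}]$.
\end{thr*}

The existence of such a star-product was predicted by Beem, Peelaers and Rastelli~\cite{BPR}.

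\begin{rem*}
All Coulomb branches in this paper are of cotangent type. We do not address uniqueness of the positive trace.
\end{rem*}

\section{Description along one affine root}\label{SecOne}

Put $O=\C[[z]]$ and $K=\C((z))$. Let $F$ be a torus acting on $N$ and commuting with $G$. Let $\TT=T\times\C^\times\times F$, where $\C^\times$ acts on $z$ by a character $\delta$. The weights of $N(K)$ are $\xi_i+\eta_i+m\delta$, where $m\in\Z$ and the $\eta_i$ are characters of $F$.

The letter $E$ stands for either equivariant Borel--Moore homology or equivariant $K$-theory of coherent sheaves, with complex coefficients. Put $\Lambda_0=E^{\C^\times\times F}(pt)$ and $R_0=E^{\TT}(pt)$. For a character $\chi$ of $\TT$ let $[\chi]\in R_0$ be $\chi$ in homology and $1-e^{-\chi}$ in $K$-theory. The Euler class of a representation is the product of $[\chi]$ over its weights.

A \emph{choice of parameters} is any commutative $\Lambda_0$-algebra $\Lambda$. Then $R=R_0\otimes_{\Lambda_0}\Lambda$ is $\Lambda[\mf t]$ or $\Lambda[T]$. In homology the images of $\delta$ and $\eta_i$ in $\Lambda$ are called $\hbar$ and $b_i+\hbar/2$. In $K$-theory the image of $e^\delta$ is called $q$.

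Let $I\subset G(O)$ be the standard Iwahori subgroup. Let $\mc P\supset I$ be a parahoric subgroup with Weyl group $W_{\mc P}$, and put $X=G(K)/\mc P$. Denote by $\Phi$ the set of positive affine roots $\alpha+k\delta$; here $\alpha\in\Delta$ and either $k>0$, or $k=0$ and $\alpha>0$. We use the following standard facts~\cite{Ku}.
\begin{itemize}
\item The $I$-orbits $X_w$ are indexed by the fixed points $w\in X^{\TT}$. The closure order is the Bruhat order, and $w$ is comparable with $s_\gamma w$ for all $\gamma\in\Phi$.
\item $X_w$ is isomorphic to a representation of $\TT$ with set of weights $\Phi_w=\{\gamma\in\Phi\mid s_\gamma w<w\}$, each of multiplicity one.
\item For $\gamma\in\Phi_w$, the orbit of $w$ under the root subgroup of $\gamma$, together with the point $s_\gamma w$, is a curve $C_{\gamma,w}\cong\mathbb P^1$. Its tangent weights at $w$ and $s_\gamma w$ are $\gamma$ and $-\gamma$.
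\end{itemize}

Let $L\subset N(K)$ be a subspace stable under $\mc P$ and $\TT$, with $z^jN(O)\subset L\subset z^{-j}N(O)$ for some $j$. Consider
\[\mc R=\{(g\mc P,\psi)\in X\times L\mid \psi\in gL\}.\]
Over a finite union of cells all fibers of $\mc R$ contain $z^dL$ for large $d$. As in~\cite{BFN}, $E(\mc R)$ is defined by dividing by $z^dL$ and passing to the limit over closed finite unions of cells. We omit $d$ from the notation. Put
\[\mc A=E^{\mc P\rtimes(\C^\times\times F)}(\mc R)\otimes_{\Lambda_0}\Lambda,\qquad \mc B=E^{\TT}(\mc R)\otimes_{\Lambda_0}\Lambda .\]
For $\mc P=G(O)$ and $L=N(O)$ the first of these is $\mc A_{G,N}$. For $\mc P=I$ it is an Iwahori Coulomb branch. With complex coefficients, restriction to a maximal torus is an isomorphism onto the Weyl group invariants (see e.g.\ \cite[Chapter~6]{CG}), and taking invariants commutes with base change. Thus
\begin{equation}\label{EqInv}
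\mc A=\mc B^{W_{\mc P}}.
\end{equation}

Let $r_w$ be the class of the fiber $\mc R_w$, and put $D_w=\prod_{\gamma\in\Phi_w}[\gamma]$. By Lemma~\ref{LemCells}, $\mc B$ has an $R$-basis $\sigma_w$ such that
\begin{equation}\label{EqTriangular}
r_w\in D_w\sigma_w+\sum_{v<w}R\sigma_v .
\end{equation}
The elements $[\gamma]$, $\gamma\in\Phi$, are not zero divisors in $R$ by Lemma~\ref{LemCoprime}. Inverting all of them gives a ring $R_{loc}$ and an embedding
\[\mc B\subset\mc B_{loc}=\bigoplus_w R_{loc}\,r_w .\]
The group $W_{\mc P}$ acts on the coefficients and permutes the $r_w$. The restriction of this embedding to $\mc A$ is the localization map.

If $V$ is a representation of $\ker\gamma\subset\TT$, its weights are characters of $\TT$ defined modulo $\gamma$. So its Euler class is well defined in $R_0/[\gamma]$.

\begin{lem}\label{LemCurve}
Let $\gamma\in\Phi_w$ and $v=s_\gamma w$.
\begin{enumerate}
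\item The virtual representation $\mc R_v-\mc R_w$ of $\ker\gamma$ is an actual representation. Denote its Euler class by $c_{\gamma,w}\in R_0/[\gamma]$.
\item There are a lift $\tilde c_{\gamma,w}\in R_0$ of $c_{\gamma,w}$ and a class $\epsilon_{\gamma,w}\in E^\TT(\mc R|_{C_{\gamma,w}})$ such that
\[r_w=[\gamma]\,\epsilon_{\gamma,w}+\tilde c_{\gamma,w}\,r_v.\]
\end{enumerate}
\end{lem}
\begin{proof}
Write $C=C_{\gamma,w}$. The root subgroup of $\gamma$ acts on $\mc R$ and is transitive on $C\setminus\{v\}$. So over $C\setminus\{v\}$ the space $\mc R$ is a subbundle of the trivial bundle with fiber $L/z^dL$. Since $C$ is a smooth curve and Grassmannians are proper, it extends uniquely to a subbundle $\mc V$ over $C$. This subbundle is $\TT$-stable, and it lies in $\mc R$ because $\mc R$ is closed.

The diagonalizable group $\ker\gamma$ acts trivially on $C$. Hence the fibers $\mc V_v$ and $\mc V_w=\mc R_w$ are isomorphic representations of it. Therefore $\mc R_v-\mc R_w$ is represented by $Q=\mc R_v/\mc V_v$, which proves (1).

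Let $1_w,1_v,1_C\in E^\TT(C)$ be the classes of the two points and of the curve. The localization formula on $\mathbb P^1$ gives $1_w=[\gamma]1_C+\zeta1_v$, where $\zeta=1$ in homology and $\zeta=e^{-\gamma}$ in $K$-theory. Pull this identity back to $\mc V$ and push it forward to $\mc R|_C$. The class $1_w$ becomes $r_w$. The class $1_v$ becomes the class of the linear subspace $\mc V_v\subset\mc R_v$, which is $r_v$ times the Euler class of $Q$. Since $\zeta\equiv1$ modulo $[\gamma]$, we get (2), with $\epsilon_{\gamma,w}$ the class of $\mc V$.
\end{proof}

When $s_\gamma w=w$ we put $c_{\gamma,w}=1$. Let $R_\gamma\subset R_{loc}$ be obtained from $R$ by inverting $[\gamma']$ for all $\gamma'\in\Phi\setminus\{\gamma\}$. We say that $f\in R_{loc}$ has \emph{at most a simple pole} at $\gamma$ if $[\gamma]f\in R_\gamma$. In that case $\Res_\gamma f$ denotes the class of $[\gamma]f$ in $R_\gamma/[\gamma]$.

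\begin{prop}\label{PropOne}
Fix $\gamma\in\Phi$. An element $\sum f_wr_w\in\mc B_{loc}$ lies in $R_\gamma\otimes_R\mc B$ if and only if every $f_w$ has at most a simple pole at $\gamma$ and
\begin{equation}\label{EqRes}
\Res_\gamma f_{s_\gamma w}+c_{\gamma,w}\Res_\gamma f_w=0\qquad\text{whenever }s_\gamma w\le w .
\end{equation}
\end{prop}
\begin{proof}
Put $\epsilon_{\gamma,w}=r_w$ if $\gamma\notin\Phi_w$. By \eqref{EqTriangular} and Lemma~\ref{LemCurve}, every $\epsilon_{\gamma,w}$ is an $R$-linear combination of the $\sigma_v$ with $v\le w$. The coefficient of $\sigma_w$ is the product of $[\gamma']$ over $\gamma'\in\Phi_w\setminus\{\gamma\}$, which is a unit of $R_\gamma$. So the $\epsilon_{\gamma,w}$ form a basis of $R_\gamma\otimes_R\mc B$.

By Lemma~\ref{LemCurve}, the coordinates of $\sum f_wr_w$ in this basis are as follows. A point $w=s_\gamma w$ contributes $f_w$. A pair $v=s_\gamma w<w$ contributes $[\gamma]f_w$ and $f_v+\tilde c_{\gamma,w}f_w$. An element of $R_{loc}$ lies in $R_\gamma$ exactly when it has at most a simple pole at $\gamma$ with zero residue. Hence all coordinates lie in $R_\gamma$ exactly under the stated conditions. (For $w=s_\gamma w$, relation~\eqref{EqRes} says $2\Res_\gamma f_w=0$.)
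\end{proof}

\section{General case}

We first assume that the poles do not collide:
\begin{equation}\label{EqSep}
[m\delta]\text{ is not a zero divisor in }\Lambda\text{ for any integer }m\ne0 .
\end{equation}
This is no restriction on the flavors. For $\Lambda=\C$ it means that $\hbar\ne0$, or that $q$ is not a root of unity. It also holds when $\hbar$ or $q$ is a variable.

\begin{thr}\label{ThrMain}
Assume~\eqref{EqSep}. For any $G,N,\mc P,L$, in homology and in $K$-theory, the image of $\mc A$ in $\mc B_{loc}$ consists of the $W_{\mc P}$-invariant elements $\sum f_wr_w$ such that, for each $\gamma\in\Phi$, all $f_w$ have at most a simple pole at $\gamma$ and \eqref{EqRes} holds.
\end{thr}
\begin{proof}
By Lemma~\ref{LemCoprime} we have $\bigcap_\gamma R_\gamma=R$. Since $\mc B$ is free over $R$, it follows that $\mc B=\bigcap_\gamma R_\gamma\otimes_R\mc B$. Now apply Proposition~\ref{PropOne} and~\eqref{EqInv}.
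\end{proof}

Without~\eqref{EqSep}, parallel affine roots have to be handled together. Fix a root $\alpha>0$. Let $\Phi^\alpha$ be the set of elements of $\Phi$ of the form $\pm\alpha+k\delta$, and put
\[\Phi^\alpha_w=\Phi_w\cap\Phi^\alpha,\qquad \ell_w=\abs{\Phi_w^\alpha},\qquad D_w^\alpha=\prod_{\gamma\in\Phi^\alpha_w}[\gamma].\]
Let $R^\alpha\subset R_{loc}$ be obtained from $R$ by inverting $[\gamma]$ for all $\gamma\in\Phi\setminus\Phi^\alpha$.

In homology put $y=\alpha$, and let $R'\subset R_0$ be the $\Lambda_0$-subalgebra generated by the linear forms on $\mf t$ that vanish on $\check\alpha$. In $K$-theory put $y=e^\alpha$, and let $R'$ be the $\Lambda_0$-span of the $e^\chi$, where $\chi$ runs over a set of representatives of the characters of $T$ modulo $\Z\alpha$. Then $R_0=\bigoplus_jR'y^j$, with $j\ge0$ or $j\in\Z$ respectively. We say that the elements of $\bigoplus_{0\le j<\ell}R'y^j$ have \emph{degree less than $\ell$}. For $\gamma\in\Phi^\alpha$ the element $[\gamma]$ is a unit times $y-y_\gamma$. The $y_\gamma\in\Lambda_0$ are pairwise distinct, and in $K$-theory they are invertible.

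\begin{defn}\label{DefPhi}
For fixed points $u,w$ define $\phi^\alpha_{u,w}$ by induction on $w$. Put $\phi^\alpha_{u,u}=D_u^\alpha$. For $w\ne u$ let $\phi^\alpha_{u,w}$ be the Lagrange interpolation polynomial in $y$, of degree less than $\ell_w$, determined by
\begin{equation}\label{EqInterp}
\phi^\alpha_{u,w}\equiv c_{\gamma,w}\,\phi^\alpha_{u,s_\gamma w}\pmod{[\gamma]}\qquad\text{for all }\gamma\in\Phi_w^\alpha .
\end{equation}
\end{defn}

Interpolation divides by the differences $y_\gamma-y_{\gamma'}$. So a priori $\phi^\alpha_{u,w}$ is defined only over the fraction field of $\Lambda_0$.

\begin{thr}\label{ThrCollide}
All $\phi^\alpha_{u,w}$ lie in $R_0$. For every choice of parameters $\Lambda$, the image of $\mc A$ in $\mc B_{loc}$ consists of the $W_{\mc P}$-invariant elements $\sum f_wr_w$ such that
\[\sum_w\phi^\alpha_{u,w}f_w\in R^\alpha\qquad\text{for all }\alpha>0\text{ and all }u\in X^\TT .\]
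\end{thr}
\begin{proof}
Let $X^\alpha\subset X$ be the fixed locus of the identity component of $\ker\alpha\subset T$, and let $\mc B^\alpha=E^\TT(\mc R|_{X^\alpha})$. By Lemma~\ref{LemCells}, $\mc B^\alpha$ has an $R_0$-basis $\sigma_w^\alpha$ with $r_w\in D^\alpha_w\sigma^\alpha_w+\sum_{u<w}R_0\sigma_u^\alpha$.

We construct a new basis $\tau_w\in\sigma_w^\alpha+\sum_{u<w}R_0\sigma^\alpha_u$ by induction on $w$. Write $r_w=D_w^\alpha\sigma_w^\alpha+\sum_{u<w}p_u\tau_u$. Up to a unit, $D_w^\alpha$ is a monic polynomial in $y$ over $\Lambda_0$ of degree $\ell_w$, and in $K$-theory its constant term is invertible. So we can divide with remainder in $R_0$:
\[p_u=D_w^\alpha h_u+p_{u,w},\qquad p_{u,w}\text{ of degree less than }\ell_w.\]
Put $\tau_w=\sigma_w^\alpha+\sum_{u<w}h_u\tau_u$. Setting $p_{w,w}=D^\alpha_w$, and $p_{u,w}=0$ for $u\not\le w$, we get $r_w=\sum_up_{u,w}\tau_u$.

For $\gamma\in\Phi^\alpha_w$ the curve $C_{\gamma,w}$ lies in $X^\alpha$. By Lemma~\ref{LemCurve}, $r_w-\tilde c_{\gamma,w}r_{s_\gamma w}$ is divisible by $[\gamma]$ in $\mc B^\alpha$. Taking coefficients of $\tau_u$ shows that the $p_{u,w}$ satisfy~\eqref{EqInterp}. Interpolation is unique, so $\phi^\alpha_{u,w}=p_{u,w}\in R_0$ by induction on $w$.

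By Lemma~\ref{LemCells}, the pushforward $\mc B^\alpha\to E^\TT(\mc R)$ is triangular with diagonal entries $D_w/D_w^\alpha$. These become units in $R^\alpha$, so the images of the $\tau_u$ form a basis of $R^\alpha\otimes_R\mc B$. The coordinates of $\sum f_wr_w$ in this basis are the sums $\sum_w\phi^\alpha_{u,w}f_w$. Finally, $\bigcap_\alpha R^\alpha=R$ for every $\Lambda$ by Lemma~\ref{LemCoprime}, and we conclude as in Theorem~\ref{ThrMain}.
\end{proof}

\section{Spherical case}

From now on $\mc P=G(O)$, $L=N(O)$, and $F$ rescales the irreducible summands of $N$ independently. The fixed points are the $z^\lambda$, $\lambda\in Y$, and $\mc B_{loc}=\mc A_{T,N,loc}$. For $\gamma=\alpha+k\delta\in\Phi$ we have $s_\gamma\lambda=s_\alpha(\lambda)+k\check\alpha$, and $\gamma\in\Phi_\lambda$ exactly when $k<\alpha(\lambda)$. The Euler class of $z^\lambda L/\mc R_\lambda$ is denoted by $e_\lambda$, in agreement with~\eqref{EqE}. It has $h(\lambda)=\sum_i\max(0,-\xi_i(\lambda))$ factors.

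\begin{prop}\label{PropExcess}
Let $\gamma=\alpha+k\delta\in\Phi$, $\alpha(\lambda)\ge k$ and $\mu=s_\gamma\lambda$. Then, modulo $[\gamma]$,
\[c_{\gamma,\lambda}=\prod_{i=1}^n\ \prod_{\substack{\xi_i(\mu)\le m<\xi_i(\lambda)\\ 0\le m<k\xi_i(\check\alpha)}}[\xi_i+\eta_i+m\delta]\qquad\text{and}\qquad e_\lambda=c_{\gamma,\lambda}\,e_\mu .\]
The product has $h(\lambda)-h(\mu)$ factors.
\end{prop}
\begin{proof}
We may assume $\mu\neq\lambda$. The weights of $\mc R_\lambda$ are the $\xi_i+\eta_i+m\delta$ with $m\ge0$ and $m\ge\xi_i(\lambda)$. A weight of $N$ that vanishes on $\check\alpha$ contributes equally to $\mc R_\lambda$ and $\mc R_\mu$. The other weights split into pairs $\xi+\eta$, $\xi'+\eta$, where $p=\xi(\check\alpha)>0$ and $\xi'=s_\alpha\xi$.

For such a pair, $\xi'=\xi+pk\delta$ on $\ker\gamma$. Also $\xi'(\lambda)+pk=\xi(\mu)$ and $\xi'(\mu)+pk=\xi(\lambda)$. Let $H_a$ be $1$ if $m\ge a$ and $0$ otherwise. The pair contributes $\xi+\eta+m\delta$ to $\mc R_\mu-\mc R_\lambda$ with multiplicity
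\[H_0H_{\xi(\mu)}+H_{pk}H_{\xi(\lambda)}-H_0H_{\xi(\lambda)}-H_{pk}H_{\xi(\mu)}=(H_0-H_{pk})(H_{\xi(\mu)}-H_{\xi(\lambda)}).\]
Since $pk\geq0$ and $\xi(\mu)<\xi(\lambda)$, this gives the first formula.

The spaces $z^\lambda L$ and $z^\mu L$ are fibers of one equivariant vector bundle on $C_{\gamma,\lambda}$, so they are isomorphic representations of $\ker\gamma$. Hence $z^\lambda L/\mc R_\lambda$ is the sum of $z^\mu L/\mc R_\mu$ and $\mc R_\mu-\mc R_\lambda$. Comparing Euler classes and dimensions gives the other two claims.
\end{proof}

Together with Theorem~\ref{ThrMain}, this proves the first theorem of the introduction. The relations there with $k=0$ have $c=1$, and they follow from $W$-invariance and simplicity of the poles.

\begin{example}
Let $G=\mathrm{SL}_2$, let $N$ be a sum of copies of $\C^2$, and let $B$ be the product of their flavors. We work in homology and write $j$ for $j\check\alpha$. Then $c_{\alpha,1}=1$ and $c_{\alpha+\delta,1}=c_{-\alpha+\delta,-1}=B$. By Theorem~\ref{ThrCollide}, a $W$-invariant element $f_{-1}r_{-1}+f_0+f_1r_1$ lies in $\mc A$ exactly when
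\[f_0+B(f_{-1}+f_1),\qquad(\hbar-\alpha)f_{-1}+(\hbar+\alpha)f_1,\qquad\alpha(\alpha+\hbar)f_1\]
are polynomials. This holds for all flavors and all $\hbar$, including $\hbar=0$.
\end{example}

Now take homology with $\Lambda=\C$ and $\hbar=1$. Let $S$ be the set of $W$-invariant elements $\sum f_\lambda r_\lambda$ such that all poles of the $f_\lambda$ are simple and
\begin{equation}\label{EqOld}
\Res_{\alpha,k}(e_\mu f_\mu)+\Res_{\alpha,k}(e_\lambda f_\lambda)=0
\end{equation}
for all $\alpha,k,\lambda,\mu$ as in~\eqref{EqC}. Up to the sign convention for $k$, this is the set in the main theorem of~\cite{K}, whose coefficients are $a_\lambda=e_\lambda f_\lambda$.

\begin{cor}\label{CorCompare}
We have $\mc A_{G,N}\subset S$. The inclusion is strict if and only if some weight has the form $\xi_i=\kappa\alpha$, with $\alpha\in\Delta$ and $\kappa>0$, and
\[b_i\in(\tfrac12+\kappa+\Sigma_\kappa)\cup(-\tfrac12-\Sigma_\kappa),\qquad\text{where }\Sigma_\kappa=\Z_{\ge0}+\kappa\Z_{\ge0}.\]
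In particular, $\mc A_{G,N}=S$ for all $G,N$ when $\abs{\Re b_i}<\frac12$ for all $i$.
\end{cor}
\begin{proof}
By Proposition~\ref{PropExcess}, relation~\eqref{EqOld} is $e_\mu$ times~\eqref{EqRes}. This gives the inclusion. It also gives equality, unless
\begin{equation}\label{EqBad}
\alpha+k\text{ divides }e_\mu\text{ for some }\alpha\in\Delta,\ k>0\text{ and }\mu\text{ with }\alpha(\mu)\le k .
\end{equation}
Suppose that \eqref{EqBad} holds, and let $\sum f_\nu r_\nu=\sum_{w\in W}(w\alpha+k)^{-1}r_{w\mu}$. All $e_\nu f_\nu$ are polynomials, so this element lies in $S$. The residue $\Res_{\alpha,k}f_\nu$ is the number of $w$ with $w\alpha=\alpha$ and $w\mu=\nu$. It is positive for $\nu=\mu$ and zero when $\alpha(\nu)\ne\alpha(\mu)$. Hence \eqref{EqRes} fails for $\lambda=s_\alpha(\mu)+k\check\alpha$, and the inclusion is strict.

It remains to make~\eqref{EqBad} explicit. A factor $\xi_i+b_i+m+\frac12$ of $e_\mu$, where $\xi_i(\mu)\le m<0$, is proportional to $\alpha+k$ in two cases. In the first, $\xi_i=\kappa\alpha$ and $b_i=\kappa k-m-\frac12$. Taking $\alpha(\mu)\ll0$ allows any $k>0$ and $m<0$, which gives the set $\frac12+\kappa+\Sigma_\kappa$. In the second, $\xi_i=\kappa(-\alpha)$ and
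\[b_i=-\tfrac12-\kappa\,(k-\alpha(\mu))-(m-\xi_i(\mu)).\]
The two brackets are nonnegative integers, and taking $\alpha(\mu)\gg0$ allows any values for them. This gives the set $-\frac12-\Sigma_\kappa$.
\end{proof}

\section{Sphere trace}

We keep $\hbar=1$ and write $\mc A=\mc A_{G,N}$. In this section the $b_i$ are purely imaginary and $\mc M_{G,N}$ is \emph{conical}, that is,
\begin{equation}\label{EqConical}
\sum_{i=1}^n\abs{\xi_i(x)}>\sum_{\alpha\in\Delta}\abs{\alpha(x)}\qquad\text{for all nonzero }x\in\mf t_\R .
\end{equation}
Put $d(\lambda)=\sum_i\abs{\xi_i(\lambda)}=2h(\lambda)+\sum_i\xi_i(\lambda)$. The character $\sum_i\xi_i$ vanishes on coroots. So for $\lambda,\mu$ as in~\eqref{EqC},
\begin{equation}\label{EqDeg}
d(\lambda)-d(\mu)=2(h(\lambda)-h(\mu)).
\end{equation}
The parity automorphism of $\mc A$ is $g(fr_\lambda)=(-1)^{d(\lambda)}fr_\lambda$. All integrals below are over $\rmi\mf t_\R$, with respect to Lebesgue measure.

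\begin{defn}[\cite{GO,K}]
The sphere trace of $a=\sum f_\lambda r_\lambda\in\mc A$ is
\[\Tsph(a)=\int f_0(x)\,\omega(x)\,dx,\qquad\omega=\frac{\prod_{\alpha\in\Delta}\sin(\pi\alpha)}{\prod_{i=1}^n\cos(\pi(\xi_i+b_i))}.\]
\end{defn}

By~\eqref{EqE} we have $r_\lambda r_{-\lambda}=P_\lambda(x+\frac\lambda2)$, where
\[P_\lambda=P_{-\lambda}=\prod_{i=1}^n\prod_{j=1}^{\abs{\xi_i(\lambda)}}\Big(\xi_i+b_i+j-\frac{\abs{\xi_i(\lambda)}+1}{2}\Big).\]
The convergence and the trace property in the next lemma are proved in~\cite{K}. The shift of the contour by $\lambda/2$ is taken from \cite{EKRS,Ga,KAb}.

\begin{lem}\label{LemShift}
The integral defining $\Tsph$ converges. For $a=\sum f_\lambda r_\lambda$ and $a'=\sum f'_\lambda r_\lambda$ in $\mc A$ we have
\begin{equation}\label{EqShift}
\Tsph(aa')=\sum_\lambda\int f_\lambda(x-\tfrac\lambda2)\,f'_{-\lambda}(x+\tfrac\lambda2)\,P_\lambda(x)\,\omega(x-\tfrac\lambda2)\,dx,
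\end{equation}
and $\Tsph(aa')=\Tsph(a'g(a))$.
\end{lem}
\begin{proof}
The integrand of $\Tsph(aa')$ is the sum over $\lambda$ of the functions
\[\Big(f_\lambda(x)f'_{-\lambda}(x+\lambda)\prod_{\alpha\in\Delta}\sin(\pi\alpha(x))\Big)\cdot\frac{P_\lambda(x+\frac\lambda2)}{\prod_i\cos(\pi(\xi_i(x)+b_i))}.\]
Consider such a function on the tube where $\Re x$ lies on the segment from $0$ to $-\lambda/2$. The poles of $f_\lambda$ and $f'_{-\lambda}$ are simple, so the first factor is entire. On the tube it is bounded by a polynomial times $\exp(\pi\sum_{\alpha\in\Delta}\abs{\alpha(\Im x)})$.

A zero $\xi_i+b_i+m+\frac12=0$ of the $i$-th cosine meets the tube only if $m+\frac12$ lies between $0$ and $\xi_i(\lambda)$. These linear functions are the factors of $P_\lambda(x+\frac\lambda2)$ with index $i$. So the second factor is holomorphic near the tube, and it is bounded there by a polynomial times $\exp(-\pi\sum_i\abs{\xi_i(\Im x)})$.

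By~\eqref{EqConical} the product decays exponentially, uniformly on the tube. Taking $a'=1$ gives convergence. Cauchy's theorem in the direction of $\lambda$ allows us to replace $x$ by $x-\frac\lambda2$, which gives~\eqref{EqShift}. The trace property follows from~\eqref{EqShift} and the identity $\omega(x+\lambda)=(-1)^{d(\lambda)}\omega(x)$.
\end{proof}

For a function $f$ on $\mf t$ put $f^\dagger(x)=\overline{f(-\bar x)}$. Define
\[\rho(fr_\lambda)=\varepsilon(\lambda)f^\dagger r_{-\lambda},\qquad\varepsilon(\lambda)=(-1)^{h(\lambda)+\sum_{\beta>0}\beta(\lambda)}.\]

\begin{prop}\label{PropRho}
The map $\rho$ is an antilinear automorphism of $\mc A$, and $\rho^2=g$.
\end{prop}
\begin{proof}
The map $ft^\lambda\mapsto(-1)^{\sum_{\beta>0}\beta(\lambda)}f^\dagger t^{-\lambda}$ is an antilinear automorphism of the algebra of difference operators with meromorphic coefficients. Let $J=\prod_i\Gamma(\xi_i+b_i+\frac12)$. Since $\bar b_i=-b_i$, we have $(\xi_i+b_i+j)^\dagger=-(\xi_i+b_i-j)$ for real $j$. Therefore
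\[\frac{J(x-\lambda)}{J(x)}=(-1)^{h(\lambda)}\frac{e_\lambda^\dagger}{e_{-\lambda}} .\]
It follows that $\rho$ is the above automorphism followed by $a\mapsto JaJ^{-1}$. So $\rho$ is multiplicative on $\mc A_{T,N,loc}$. We have $\rho^2=g$ because $h(\lambda)+h(-\lambda)=d(\lambda)$.

We now check that $\rho$ preserves the conditions of the main theorem. The function $\varepsilon$ is $W$-invariant, so $\rho$ commutes with $W$. Simple poles stay simple, and $\Res_{-\alpha,k}(f^\dagger)=(\Res_{\alpha,k}f)^\dagger$. Thus the relation for $a$ at $(\alpha,k,\lambda)$ gives the relation for $\rho(a)$ at $(-\alpha,k,-\lambda)$, provided that
\begin{equation}\label{EqDagger}
c_{-\alpha,k,-\lambda}=\varepsilon(\lambda)\varepsilon(\mu)\,c_{\alpha,k,\lambda}^\dagger\qquad\text{on the hyperplane }\alpha=k.
\end{equation}
The number $\sum_{\beta>0}\beta(\check\alpha)$ is even, so $\varepsilon(\lambda)\varepsilon(\mu)=(-1)^{h(\lambda)-h(\mu)}$. By Proposition~\ref{PropExcess} this is one sign for each factor of $c_{\alpha,k,\lambda}$. Hence the right side of~\eqref{EqDagger} is $\prod(\xi_i+b_i-m-\frac12)$, taken over the index set in~\eqref{EqC}. The substitution
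\[(\xi_i,m)\mapsto(s_\alpha\xi_i,\ k\xi_i(\check\alpha)-1-m)\]
is a bijection from this index set to that of $c_{-\alpha,k,-\lambda}$. On $\alpha=k$ we have $s_\alpha\xi_i=\xi_i-k\xi_i(\check\alpha)$, so corresponding factors agree. This proves~\eqref{EqDagger}.
\end{proof}

\begin{thr}\label{ThrPositive}
For every nonzero $a=\sum f_\lambda r_\lambda\in\mc A$,
\[\Tsph(a\rho(a))=\sum_\lambda\int\abs{f_\lambda(x-\tfrac\lambda2)}^2\,\abs{P_\lambda(x)\,\omega(x-\tfrac\lambda2)}\,dx>0 .\]
\end{thr}
\begin{proof}
Take $a'=\rho(a)$ in~\eqref{EqShift}. For $x\in\rmi\mf t_\R$ we have $f'_{-\lambda}(x+\frac\lambda2)=\varepsilon(\lambda)\overline{f_\lambda(x-\frac\lambda2)}$. So it suffices to show that $\varepsilon(\lambda)P_\lambda(x)\omega(x-\frac\lambda2)$ is positive almost everywhere on $\rmi\mf t_\R$.

Let $\beta>0$ and $\beta(x)=\rmi u$. The roots $\pm\beta$ contribute $\sinh^2(\pi u)$ to $\omega(x-\frac\lambda2)$ if $\beta(\lambda)$ is even, and $-\cosh^2(\pi u)$ if it is odd. So the numerator of $\omega(x-\frac\lambda2)$ has sign $(-1)^{\sum_{\beta>0}\beta(\lambda)}$.

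Now fix $i$, and put $s=\xi_i(x)+b_i\in\rmi\R$ and $p=\abs{\xi_i(\lambda)}$. The reflection formula for $\Gamma$ gives
\[\frac{\prod_{j=1}^p(s+j-\frac{p+1}2)}{\cos(\pi(s-\frac p2))}=\frac1\pi\,\Gamma\Big(\frac{p+1}2+s\Big)\Gamma\Big(\frac{p+1}2-s\Big)>0 .\]
This is the contribution of $\xi_i$ when $\xi_i(\lambda)\ge0$. When $\xi_i(\lambda)<0$ the denominator is $\cos(\pi(s+\frac p2))$, which changes the sign by $(-1)^p$. So the weights together contribute the sign $(-1)^{h(\lambda)}$, and the total sign is $\varepsilon(\lambda)$.
\end{proof}

For the rest of the section let all $b_i=0$. There is then one more symmetry. Put $\Pi=\prod_{\beta>0}\beta$ and define
\[\theta\Big(\sum f_\lambda r_\lambda\Big)=\sum f^\theta_\lambda r_\lambda,\qquad f^\theta_\lambda(x)=\rmi^{d(\lambda)}\,\frac{\Pi(x+\lambda)}{\Pi(x)}\,f_\lambda(-x-\lambda).\]

\begin{prop}\label{PropTheta}
The map $\theta$ is an antiautomorphism of $\mc A$, and $\Tsph\circ\theta=\Tsph$.
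\end{prop}
\begin{proof}
We have $e_\lambda(-x-\lambda)=(-1)^{h(\lambda)}e_\lambda(x)$. So $\theta$ is the antiautomorphism $f(x)t^\lambda\mapsto\rmi^{\sum_i\xi_i(\lambda)}t^\lambda f(-x)$ followed by $a\mapsto\Pi^{-1}a\Pi$. It commutes with $W$, and $\theta^2=g$. The trace is preserved because $f_0^\theta(x)=f_0(-x)$ and $\omega$ is even. It remains to prove that $\theta(\mc A)\subset\mc A$.

The residue relations with $\mu=\lambda$ say that $f_\lambda$ is regular along $\alpha+\alpha(\lambda)=0$ for every root $\alpha$. So $f_\lambda(-x-\lambda)$ is regular along $\alpha=0$. It follows that $f^\theta_\lambda$ has simple poles and is regular along $\alpha+\alpha(\lambda)=0$. The relations along $\alpha=0$ are automatic. This leaves the relations at $(\alpha,l,\lambda)$ with $0<l<\alpha(\lambda)$.

Put $k=\alpha(\lambda)-l$. The partner of $\lambda$ in~\eqref{EqC} is $\mu=\lambda-l\check\alpha$ for $(\alpha,k)$, and $\nu=\lambda-k\check\alpha=s_\alpha\mu$ for $(\alpha,l)$. Let $\alpha(x)=-l$ and $x'=-x-\lambda$. Then $\alpha(x')=-k$ and $s_\alpha(x+\nu)=x+\lambda$. Put $C=-\Pi(x+\lambda)/\Pi(x)$. Using $f_\nu=s_\alpha f_\mu$ and $s_\alpha\Pi=-\Pi$, we get
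\[(\Res_{\alpha,l}f^\theta_\lambda)(x)=\rmi^{d(\lambda)}C\,(\Res_{\alpha,k}f_\lambda)(x'),\qquad(\Res_{\alpha,l}f^\theta_\nu)(x)=\rmi^{d(\mu)}C\,(\Res_{\alpha,k}f_\mu)(x').\]
The substitution $m\mapsto\xi_i(\lambda)-1-m$ in~\eqref{EqC}, together with~\eqref{EqDeg}, gives
\[c_{\alpha,l,\lambda}(x)=(-1)^{h(\lambda)-h(\mu)}c_{\alpha,k,\lambda}(x')=\rmi^{d(\mu)-d(\lambda)}c_{\alpha,k,\lambda}(x').\]
So the relation for $\theta(a)$ at $(\alpha,l,\lambda)$ is $\rmi^{d(\mu)}C$ times the relation for $a$ at $(\alpha,k,\lambda)$.
\end{proof}

Give $\mf t^*$ and $\hbar$ degree $2$, and give $r_\lambda$ degree $d(\lambda)$. This defines the conical grading on the Coulomb branch over $\C[\hbar]$, and on its quotient $A=\C[\mc M_{G,N}]$ by $\hbar$. Since $\deg\sigma_\lambda\ge d(\lambda)-\sum_{\alpha\in\Delta}\abs{\alpha(\lambda)}$, condition~\eqref{EqConical} shows that $A=\bigoplus_{m\ge0}A_m$, with $A_0=\C$ and $\dim A_m<\infty$.

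A \emph{star-product} on $A$ is an associative product $a*a'=\sum_{j\ge0}C_j(a,a')$ such that $C_j$ has degree $-2j$, $C_0$ is the usual product, and $C_1(a,a')-C_1(a',a)$ is the Poisson bracket. Following \cite{BPR,ES}, we call it
\begin{itemize}
\item \emph{short} if $C_j(A_m,A_{m'})=0$ for $j>\min(m,m')$;
\item \emph{even} if $C_j(a',a)=(-1)^jC_j(a,a')$;
\item \emph{unitary} if it has a degree-preserving antilinear automorphism $\rho$, with $\rho^2=(-1)^m$ on $A_m$, such that the constant term of $a*\rho(a)$ is positive for all $a\ne0$.
\end{itemize}

\begin{cor}\label{CorStar}
Every conical Coulomb branch $\mc M_{G,N}$ has an even unitary short star-product.
\end{cor}
\begin{proof}
We use the passage from traces to star-products of Kontsevich and Etingof--Stryker~\cite{ES}. Setting $\hbar=1$ turns the grading into a filtration of $\mc A$ with $\gr\mc A=A$. The localization map is injective at $\hbar=0$ as well (Section~\ref{SecOne}). Hence $\mc A_{\le m}$ consists of the elements of $\mc A$ with $2\deg f_\lambda+d(\lambda)\le m$ for all $\lambda$, where $\deg f_\lambda$ is the usual degree of a rational function. So $g,\rho,\theta$ preserve the filtration, and $g$ and $\theta$ act on $A_m$ by $(-1)^m$ and $\rmi^m$.

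By Theorem~\ref{ThrPositive} the form $\Tsph(a\rho(a'))$ is positive definite. Identify $A_m$ with the orthogonal complement of $\mc A_{\le m-1}$ in $\mc A_{\le m}$, and let $*$ be the product of $\mc A$. The complement is defined by the condition $\Tsph(a\,\mc A_{\le m-1})=0$, or equivalently by $\Tsph(\mc A_{\le m-1}\,a)=0$. The maps $g,\theta$ preserve $\Tsph$, and $\rho$ conjugates it. So all three preserve each $A_m\subset\mc A$. In particular $g=(-1)^m$ and $\theta=\rmi^m$ on it. The first equality shows that $*$ lowers degrees by even amounts, so it is a star-product. The second, together with $\theta(aa')=\theta(a')\theta(a)$, shows that it is even.

Let $a\in A_m$, $a'\in A_{m'}$ and $a''\in\mc A_{\le l}$, where $l<\abs{m-m'}$. If $m>m'$, then $a'a''\in\mc A_{\le m-1}$ and so $\Tsph(aa'a'')=0$. If $m<m'$, then $\Tsph(aa'a'')=\Tsph(a'a''g(a))=0$ for the same reason. So $aa'$ has no components of degree below $\abs{m-m'}$, which is shortness. Finally, the constant term of $a$ is $\Tsph(a)/\Tsph(1)$, so unitarity follows from Theorem~\ref{ThrPositive}.
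\end{proof}

\appendix
\section{Cells and denominators}

We prove the two auxiliary facts used above, in the setting of Section~\ref{SecOne}. The first is a form of the cellular fibration lemma \cite[Section~5.5]{CG}. Let $\sigma_w$ and $\sigma^\alpha_w$ be the classes of the closures of $\mc R|_{X_w}$ and $\mc R|_{X_w\cap X^\alpha}$.

\begin{lem}\label{LemCells}
The $\sigma_w$ form an $R_0$-basis of $E^\TT(\mc R)$, and the $\sigma^\alpha_w$ form an $R_0$-basis of $E^\TT(\mc R|_{X^\alpha})$. Modulo basis elements with indices $v<w$, we have $r_w=D_w\sigma_w$ in the first module and $r_w=D_w^\alpha\sigma_w^\alpha$ in the second, and the pushforward of $\sigma_w^\alpha$ is $(D_w/D_w^\alpha)\sigma_w$.
\end{lem}
\begin{proof}
The group $I$ acts on $\mc R$ and is transitive on $X_w$. So $\mc R|_{X_w}$ is a vector bundle over an affine space, and $E^\TT(\mc R|_{X_w})$ is freely generated by the fundamental class. If $Z$ is a closed finite union of cells and $X_w$ is open in $Z$, the sequence
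\[E^\TT(\mc R|_{Z\setminus X_w})\to E^\TT(\mc R|_Z)\to E^\TT(\mc R|_{X_w})\to0\]
is exact. By induction, the $\sigma_w$ with $w\in Z^\TT$ generate $E^\TT(\mc R|_Z)$. The fixed locus of $\TT$ in $\mc R|_Z$ is a disjoint union of $\abs{Z^\TT}$ vector spaces. By the localization theorem the module has rank $\abs{Z^\TT}$, so these generators are independent.

The intersection $X_w\cap X^\alpha$ is the linear subspace of $X_w$ with weights $\Phi^\alpha_w$, so the same argument applies to $X^\alpha$. The three formulas are obtained by restricting to the cell of $w$. There the class of the preimage of a linear subspace is the fundamental class times the Euler class of the quotient.
\end{proof}

\begin{lem}\label{LemCoprime}
For every $\Lambda$, the elements $[\gamma]$, $\gamma\in\Phi$, are not zero divisors in $R$, and $\bigcap_{\alpha>0}R^\alpha=R$. If \eqref{EqSep} holds, then also $\bigcap_{\gamma\in\Phi}R_\gamma=R$.
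\end{lem}
\begin{proof}
Let $\gamma=\alpha+k\delta$ and $\gamma'=\beta+l\delta$ be distinct elements of $\Phi$. In homology $[\gamma]$ is monic in a linear coordinate on $\mf t$, so it is not a zero divisor. If $\beta\ne\pm\alpha$, the same is true of $[\gamma']$ in the polynomial ring $R/[\gamma]$.

In $K$-theory each $\lambda\in Y$ defines a $\Z$-grading on $R$. In a $\Z$-graded ring, $1-u$ is not a zero divisor if $u$ is homogeneous of nonzero degree. This applies to $[\gamma]$ in $R$ when $\alpha(\lambda)\ne0$. If $\beta\neq\pm\alpha$, it applies to $[\gamma']$ in $R/[\gamma]$ when we choose $\lambda$ with $\alpha(\lambda)=0\ne\beta(\lambda)$.

If $\beta=\pm\alpha$, then in both theories $[\gamma']\equiv[m\delta]$ modulo $[\gamma]$ for some $m\ne0$. The ring $R/[\gamma]$ is free over $\Lambda$. So under~\eqref{EqSep}, $[\gamma']$ is again not a zero divisor in it.

Now let $f=p/D$ belong to one of the two intersections, where $p\in R$ and $D$ is a product of as few elements $[\gamma]$ as possible. Suppose that some $[\gamma]$ occurs in $D$. By assumption and by the above, $D'f\in R$ for some $D'$ that is not a zero divisor modulo $[\gamma]$. Then $D'p\in[\gamma]R$, so $p\in[\gamma]R$, and we can cancel $[\gamma]$. This contradicts the choice of $D$. Hence $D=1$ and $f\in R$.
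\end{proof}

\end{document}
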